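# The hard sphere process in high dimensions: Equation of state using the generator approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equation of state of the hard sphere process in $\mathbb R^d$ is given by its first two virial terms, with an error exponentially small in $d$, for packing fractions up to $cd\,2^{-d}$ and any $c<(1-\log 2)/2$. In this range it confirms a prediction made by Frisch, Rivier and Wyler in 1985. We also obtain a local Poisson approximation in total variation, and show that the predicted entropy is a lower bound up to packing fraction $(\frac12-o(1))\,d\log d\;2^{-d}$.

The proofs compare spatial birth processes whose rates interpolate between the intensity and the conditional intensity.

*Keywords:* Conditional intensity, hard spheres, equation of state, birth process, Stein's method.

## 1. Introduction

The hard sphere process is a Poisson process conditioned on having no two points at distance less than one. It is the standard inhibitory model of spatial statistics and the standard model of a liquid in statistical physics. No formula is known for its intensity $\rho$ in terms of its activity $\beta$ in any dimension $d\ge2$. Throughout we measure volume in units of the unit ball, so that the spheres cover a fraction $2^{-d}\rho$ of space.

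Frisch, Rivier and Wyler (1985) predicted that the model becomes solvable as $d\to\infty$. With $P$ the pressure and $s$ the entropy per point relative to the Poisson process, the prediction reads
$$\rho e^{\rho}\approx\beta,\qquad P\approx\rho+\rho^2/2,\qquad s\approx-\rho/2; \tag{1}$$
see also Frisch and Percus (1999). These formulae underlie the mean-field theory of the glass transition [Parisi and Zamponi (2010)]. That theory concerns intensities of order $d$ and above, where $\beta$ is exponentially large.

In this paper we prove (1) for intensities of order $d$. Put $\omega=2\sqrt d\,(2/e)^{d/2}$. We show for large $d$ and $\beta\le1/\omega$ that
$$-3(0.97)^d\le\log\frac{\rho e^\rho}{\beta}\le\omega\beta. \tag{2}$$
All three formulae in (1) follow, with exponentially small errors, for $\rho\le cd$ and any $c<c_*:=(1-\log2)/2=0.1534\ldots$ In the same range the process is locally Poisson in total variation, which is a form of the decorrelation principle of Torquato and Stillinger (2006). Up to $\rho=(\frac12-o(1))d\log d$ we prove one half of (1), namely $s\ge-\rho/2-o(1)$. We do not prove the other half beyond $c_*d$. Doing so for all multiples of $d$ would determine the exponential rate of the sphere packing density (Remark 9).

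Our argument has some resemblance to the version of Stein's method developed by Schuhmacher and Stucki (2014), following Barbour (1988). They realize a Gibbs process through a Markov process whose birth rate is the conditional intensity. An equation for the generator and the Georgii–Nguyen–Zessin equation then reduce the problem to a comparison of conditional intensities. Their bound cannot be applied directly here, since the conditional intensity equals $\beta$ on a set of relative volume $\rho/\beta$ and vanishes elsewhere. We use a time-dependent generator, whose birth rate moves from the intensity to the conditional intensity. This rate solves the associated backward equation, and applying the generator to its entropy gives the upper bound in (2).

The virial expansion [Lebowitz and Penrose (1964)] is known to converge only for bounded $\rho$. At exponentially large activities, Jenssen, Joos and Perkins (2019) proved lower bounds on $\rho$ and $P$ that agree with (1) to leading order for $\beta\le(2/\sqrt3)^d$. They also proved an entropy bound that misses (1) by a factor of two. Gil Fernández et al. (2021) extended the range of the intensity bound. The upper bounds on $\rho$ known to us at such activities, for example that of Stucki and Schuhmacher (2014), are exponentially large in $d$.

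The Fourier condition behind $\omega$ goes back to Kondratiev, Kuna and Ohlerich (2013). Göbel et al. (2026) recently derived uniqueness, analyticity and rapid mixing from it. For discrete models, Kwan and Pham (2026) and Jenssen et al. (2026) obtained variational formulae in the regime that corresponds to bounded $\beta$.

Several ingredients come from elsewhere. Theorem 4 is the easy half of a variational representation of Budhiraja, Dupuis and Maroulas (2011). The martingale in Section 6 is a continuum form of the negative-fields localization of Chen and Eldan (2022); see also Kuchukova, Vempala and Zhang (2026). The lower bound in (2) is a quantitative version of the arguments of Jenssen, Joos and Perkins (2019) and Gil Fernández et al. (2021). Section 5 combines weights in the style of Kahn (1996) with the length scale used by Campos et al. (2023), who constructed packings of intensity $(\frac12-o(1))d\log d$. Denser packings are known [Klartag (2025)], and our contribution in that range is the entropy bound.

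Section 2 fixes notation. Section 3 states three bounds on a general state space, and Section 4 applies them to hard spheres. Section 5 constructs the birth process needed at high intensities. Section 6 develops the generator approach and proves the results of Section 3.

## 2. Prerequisites

Let $\mathcal X$ be a compact metric space with a finite diffuse measure $\alpha$. We identify finite point configurations $\xi$ with counting measures.

### 2.1. Pairwise interaction processes

Let $\beta>0$, let $\varphi:\mathcal X^2\to[0,1]$ be symmetric and measurable, and put $J=1-\varphi$. Write
$$u(\xi)=\prod_{\{x,y\}\subset\xi}\varphi(x,y),\qquad w(x|\xi)=\prod_{y\in\xi}\varphi(x,y),$$
and call $\xi$ *admissible* if $u(\xi)>0$. For $0\le v\le1$ let
$$Z_v(\xi)=\sum_{n\ge0}\frac{(v\beta)^n}{n!}\int u\Big(\xi+\sum_{i=1}^n\delta_{x_i}\Big)\,\alpha(dx_1)\cdots\alpha(dx_n),\qquad Z=Z_1(\varnothing).$$

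**Definition 1.** We write $\Xi\sim\mathrm{PIP}(\beta,\varphi)$ if $\Xi$ has density $\beta^{|\xi|}u(\xi)/Z$ with respect to $\sum_n\alpha^{\otimes n}/n!$. If $\varphi$ takes only the values $0$ and $1$, we call $\Xi$ a *hard core process*.

The conditional intensity of $\Xi$ is $\beta w(x|\xi)$. The Georgii–Nguyen–Zessin equation states that for $h\ge0$
$$\mathbb E\sum_{x\in\Xi}h(x,\Xi-\delta_x)=\int\mathbb E\big[h(x,\Xi)\,\beta w(x|\Xi)\big]\,\alpha(dx). \tag{3}$$
In particular the intensity of $\Xi$ is
$$\rho(x)=\beta\,\mathbb E\,w(x|\Xi)=\beta Z_1(\delta_x)/Z\le\beta. \tag{4}$$

A *birth process with rate $a$* is an increasing family $(H_t)_{0\le t\le1}$ of configurations with $H_0=\varnothing$, in which points arrive at a bounded predictable rate $a_t(x)\,\alpha(dx)$. If $h(t,\xi)$ and $\partial_th$ are bounded, Dynkin's formula gives
$$\mathbb Eh(t,H_t)-h(0,\varnothing)=\mathbb E\int_0^t\Big(\partial_vh(v,H_v)+\int\big[h(v,H_v+\delta_y)-h(v,H_v)\big]a_v(y)\,\alpha(dy)\Big)dv. \tag{5}$$

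### 2.2. The hard sphere process

Here $\mathcal X$ is the torus $[-L/2,L/2)^d$ with $L\ge8$, and $\varphi(x,y)=\mathbb 1\{|x-y|\ge1\}$. Write $B(x,r)$ for the open ball and $B(x)=B(x,1)$. The measure $\alpha$ is Lebesgue measure scaled so that $\alpha(B(x))=1$. By translation invariance $\rho$ is constant.

We use the following standard facts [Ruelle (1969), Chapter 3].

- The pressure $P(\beta)=\lim_{L\to\infty}\log Z/\alpha(\mathcal X)$ exists.
- Let $\rho_{\max}$ be the largest intensity of a packing, and let $p_n$ be the probability that $n$ independent uniform points are admissible. For $0<\mu<\rho_{\max}$, the limit $s(\mu)=\lim n^{-1}\log p_n$ as $L\to\infty$ and $n/\alpha(\mathcal X)\to\mu$ exists.
- The concave function $\sigma(\mu)=\inf_{\beta>0}\{P(\beta)-\mu\log\beta\}$ satisfies $\sigma(0)=0$, equals $-\infty$ for $\mu>\rho_{\max}$, and
$$\sigma(\mu)=\mu\big(1-\log\mu+s(\mu)\big)\qquad\text{for }0<\mu<\rho_{\max}. \tag{6}$$

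The periodic boundary condition does not affect these limits, since partition functions on the torus lie between those of cubes with sides $L-1$ and $L$. We write $W$ for the inverse of $x\mapsto xe^x$ on $[0,\infty)$.

## 3. Bounds for pairwise interaction processes

The three theorems of this section are proved in Section 6. The first is the main result.

**Theorem 2.** *Let $\Xi\sim\mathrm{PIP}(\beta,\varphi)$. Suppose that $\omega\ge0$ satisfies*
$$\iint J(x,y)f(x)f(y)\,\alpha(dx)\alpha(dy)\ge-\omega\int f^2\,d\alpha\qquad\text{for all real }f\in L^2(\alpha). \tag{7}$$
*Then*
$$\int\rho\log\frac\beta\rho\,d\alpha\ \ge\ \iint J(x,y)\rho(x)\rho(y)\,\alpha(dx)\alpha(dy)-\omega\int\rho(\beta-\rho)\,d\alpha .$$

**Example 3.** Let $\mathcal X$ be a torus, let $J$ depend only on $x-y$, and put $G=\int J(0,y)\,\alpha(dy)>0$. Condition (7) says that all Fourier coefficients of $J$ are at least $-\omega$. Theorem 2 gives
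$$\rho e^{G\rho}\le\beta e^{\omega\beta}. \tag{8}$$
If $J$ is positive definite, then $\rho\le W(\beta G)/G$. So the Poisson-saddlepoint approximation of Baddeley and Nair (2012) is an upper bound at every activity in this case.

The other two theorems give bounds in the opposite direction.

**Theorem 4.** *Let $\Xi$ be a hard core process. Let $(H_t)$ be a birth process whose rate satisfies $a_t(x)=0$ whenever $w(x|H_{t-})=0$. Then*
$$\log Z\ge\mathbb E\int_0^1\!\!\int a_t(x)\Big(\log\frac{\beta}{a_t(x)}+1\Big)\alpha(dx)\,dt .$$

**Theorem 5.** *Let $\Xi$ be a hard core process, let $A\subset\mathcal X$ be measurable and let $K>0$. Suppose that $b^2\iint_{T\times T}J\,d\alpha\,d\alpha\le\kappa$ for all measurable $T\subset A$ and all $0\le b\le\beta$ with $b\alpha(T)\le K$. Then*
$$\mathbb P(\Xi(A)=0)\ge\exp\Big(-\int_A\rho\,d\alpha-\kappa\Big)-e^{-K}.$$

## 4. Applications to hard spheres

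In this section $\Xi$ is the hard sphere process, and
$$\omega=2\sqrt d\,(2/e)^{d/2},\qquad\kappa=0.97^d,\qquad K=1.004^d,\qquad Q=[-L/2+1,L/2-1]^d .$$
All estimates are uniform in $L$.

### 4.1. The equation of state

**Lemma 6.** (a) *Condition (7) holds with this $\omega$ for every $d\ge2$.*

(b) *For large $d$ and $\beta\le1/\omega$, the hypothesis of Theorem 5 holds for $A=Q$ with these $\kappa$ and $K$.*

*Proof.* (a) Put $\nu=d/2$. The Fourier coefficient of $J$ at a frequency $k\neq0$ is $\Gamma(\nu+1)(2/|k|)^\nu J_\nu(|k|)$, where $J_\nu$ is the Bessel function. We have $J_\nu>0$ on $(0,\nu]$ and $|J_\nu|\le1$ [Watson (1944)]. By Stirling's bound every coefficient is therefore at least
$$-\Gamma(\nu+1)(2/\nu)^\nu\ge-e\sqrt\nu\,(2/e)^\nu\ge-\omega .$$

(b) Write $\alpha(T)=r^d$. If $r<5/6$, then
$$b^2\iint_{T\times T}J\le(\beta r^d)^2\le\Big(\frac e2\cdot\frac{25}{36}\Big)^d\le\kappa .$$

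Let $r\ge5/6$. Two points of $Q$ are at distance less than one on the torus exactly when they are in $\mathbb R^d$. By Riesz's rearrangement inequality [Lieb and Loss (2001), Theorem 3.7], the double integral does not decrease when $T$ is replaced by $B(0,r)$. Thus
$$b^2\iint_{T\times T}J\le K^2\,\mathbb P(|X-X'|<1.2),$$
where $X,X'$ are independent and uniform in $B(0)$.

The set $B(0)\cap B(y)$ lies in a ball of radius $(1-|y|^2/4)^{1/2}$. The function $t(1-t^2/4)^{1/2}$ increases on $[0,1.2]$ to the value $0.96$. Hence
$$\mathbb P(|X-X'|<1.2)\le\int_0^{1.2}d\,t^{d-1}(1-t^2/4)^{d/2}\,dt\le2d\,(0.96)^d .$$
The claim follows since $1.004^2\cdot0.96<0.97$. ∎

**Theorem 7.** *For large $d$ and $0<\beta\le1/\omega$,*
$$-3\kappa\le\rho+\log(\rho/\beta)\le\omega\beta .$$

*Proof.* The upper bound is (8) with $G=1$, by Lemma 6(a). It implies $\rho\le d$.

By Theorem 5 and Lemma 6(b), every measurable $A\subset Q$ with $\rho\alpha(A)\le K/2$ satisfies
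$$\mathbb P(\Xi(A)=0)\ge e^{-\rho\alpha(A)}\big(e^{-\kappa}-e^{-K/2}\big)\ge(1-2\kappa)\,e^{-\rho\alpha(A)}. \tag{9}$$
For $A=B(0)$ the left-hand side equals $\rho/\beta$ by (4). This gives the lower bound. ∎

**Corollary 8.** *For every $0<c<c_*$ there is a $\gamma>0$ such that, as $d\to\infty$ and uniformly in $0<\beta\le e^{cd}$ and $0<\mu\le cd$,*
$$\rho=W(\beta)\big(1+O(e^{-\gamma d})\big),\qquad P(\beta)=\Big(W(\beta)+\frac{W(\beta)^2}2\Big)\big(1+O(e^{-\gamma d})\big),$$
$$s(\mu)=-\frac\mu2+O(e^{-\gamma d}).$$

*Proof.* Fix $c'\in(c,c_*)$ and put $\varepsilon=\omega e^{c'd}+3\kappa$, which is exponentially small. Let $\beta\le e^{c'd}$. As a function of $\log x$, the expression $x+\log x$ has slope at least one. So Theorem 7 gives $|\log(\rho/W(\beta))|\le\varepsilon$.

We have $\beta\,\partial_\beta\log Z=\rho\,\alpha(\mathcal X)$ and
$$\int_0^\beta W(b)\,\frac{db}b=W(\beta)+\frac{W(\beta)^2}{2}=:P_0(\beta).$$
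Integrating and letting $L\to\infty$ yields $|\log(P/P_0)|\le\varepsilon$. It also shows that the slopes of the convex function $\log\beta\mapsto P(\beta)$ lie within a factor $e^{\varepsilon}$ of $W(\beta)$.

Since $W(e^{c'd})\sim c'd$, the infimum defining $\sigma(\mu)$ is attained where $W(\beta)=\mu e^{O(\varepsilon)}$. There $|P-P_0|=O(\varepsilon\mu d)$. The corresponding infimum for $P_0$ is attained at $W(\beta)=\mu$ and equals $\mu(1-\log\mu-\mu/2)$. Hence
$$\sigma(\mu)=\mu\big(1-\log\mu-\mu/2+O(\varepsilon d)\big).$$
The same holds for slightly larger $c$, so $\mu<\rho_{\max}$, and (6) applies. ∎

**Remark 9.** (a) Since $2/\sqrt3<\sqrt{e/2}=e^{c_*}$, the bounds of Jenssen, Joos and Perkins (2019) on $\rho$ and $P$ are asymptotically sharp for $\beta\le(2/\sqrt3)^d$. Corollary 8 also removes the factor of two in their entropy bound.

(b) Suppose that $\rho_{\max}\ge a^{2d}$ for some $a\in(1,2)$ and infinitely many $d$. Dilating an optimal packing by $a$ gives centres of intensity at least $a^d$ at mutual distance at least $a$. Placing at most one point within distance $(a-1)/2$ of each centre shows that
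$$P(\beta)\ge a^d\log2\qquad\text{at }\beta=\big(2/(a-1)\big)^d .$$
The formula of Corollary 8 would give $P=O(d^2)$ there. Its validity for all $c$ would therefore imply that the optimal packing density is $2^{-d+o(d)}$.

### 4.2. Poisson approximation

**Theorem 10.** *Let $d$ be large and $\beta\le1/\omega$. Let $\Lambda\subset[-L/2+2,L/2-2]^d$ be measurable with $\alpha(\Lambda)\le1.001^d$, and let $\Pi$ be a Poisson process on $\Lambda$ with intensity $\rho$. Then*
$$d_{\mathrm{TV}}\big(\mathscr L(\Xi|_\Lambda),\mathscr L(\Pi)\big)\le\omega\beta\rho\,\alpha(\Lambda)+4\kappa .$$

For $\beta=e^{cd}$ with $c<c_*$ and $\Lambda=B(0)$, the bound is exponentially small, while $\Lambda$ contains about $cd$ points.

*Proof.* Let $\xi\subset\Lambda$ be admissible with $n\le1.002^d$ points, and put $A=\Lambda\cup\bigcup_{x\in\xi}B(x)$. Then $A\subset Q$, $\alpha(A)\le\alpha(\Lambda)+n$ and $\rho\alpha(A)\le K/2$.

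The density of $\Xi|_\Lambda$ at $\xi$ is $\beta^n\,\mathbb P(\Xi(A)=0)$, and that of $\Pi$ is $\rho^ne^{-\rho\alpha(\Lambda)}$. By (9) and Theorem 7, their ratio $R(\xi)$ satisfies
$$R(\xi)\ge(1-2\kappa)\big(\beta e^{-\rho}/\rho\big)^n\ge(1-2\kappa)e^{-n\omega\beta}\ge1-2\kappa-n\omega\beta .$$

The probability that $\Pi$ is not admissible is at most $\rho^2\iint_{\Lambda\times\Lambda}J\le\kappa$, by Lemma 6(b). Since $\mathbb E|\Pi|\le d\,(1.001)^d$, the Chernoff bound gives $\mathbb P(|\Pi|>1.002^d)\le\kappa$. The claim follows because the total variation distance equals $\mathbb E(1-R(\Pi))_+$. ∎

### 4.3. The entropy at higher intensities

**Theorem 11.** *Fix $\theta\in(0,1/2)$. For large $d$ and $1\le\mu\le(\frac12-\theta)d\log d$ we have $\mu<\rho_{\max}$ and*
$$s(\mu)\ge-\frac\mu2-e^{-d^{\theta/2}},\qquad P(\mu e^\mu)\ge\mu+\frac{\mu^2}2-e^{-d^{\theta/2}} .$$

*Proof.* Put $\eta=\exp(-d^\theta/20)$ and $\mu_1=\mu+2\eta$. Apply Theorem 4 to the birth process of Proposition 12 below, with parameter $\mu_1$. For every $\beta>0$ we obtain
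$$\frac{\log Z}{\alpha(\mathcal X)}\ge\mu_L\Big(\log\frac\beta{\mu_1}+1\Big)-\frac{\mu_1^2}2(1+6\eta).$$
Here $\mu_L\in[\mu+\eta,\mu_1]$ is the average of $\mathbb Ea_t(x)$ over $t$ and $x$, which does not depend on $\beta$. Let $L\to\infty$ along a sequence for which $\mu_L$ converges to some $\mu'$. Then
$$\sigma(\mu')\ge\mu'(1-\log\mu_1)-\mu_1^2(1+6\eta)/2>-\infty,$$
so $\mu<\mu'\le\rho_{\max}$. Since $\sigma$ is concave and $\sigma(0)=0$,
$$\frac{\sigma(\mu)}\mu\ge\frac{\sigma(\mu')}{\mu'}\ge1-\log\mu-\frac\mu2-O(\eta\mu).$$
The first claim follows from (6), and the second from $P(\beta)\ge\sigma(\mu)+\mu\log\beta$. ∎

## 5. A spatial birth process for hard spheres

We look for a birth process whose rate at $x$ drops to zero when a point is born in $B(x)$, and otherwise grows just fast enough to keep its mean constant. The growth is switched off at the rare places where this would create large correlations.

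**Proposition 12.** *Fix $\theta\in(0,1/2)$ and put $\eta=\exp(-d^\theta/20)$. For large $d$ and $1\le\mu\le(\frac12-\theta)d\log d+1$ there is a birth process as in Theorem 4 such that, for all $x$ and $t$,*
$$\mu-\eta\le\mathbb E\,a_t(x)\le\mu,\qquad\mathbb E\,a_t(x)\log\frac{a_t(x)}\mu\le t\mu^2(1+6\eta).$$

Put $r=d^{-(1-\theta)/2}$, $\ell=r^2/100$ and $M=(1+\theta/2)\mu$. For large $d$ we have $M\le(\frac12-\frac{3\theta}4)d\log d$, and hence
$$d^3r^de^M\le\eta^2. \tag{10}$$

Let $\mathcal Y$ be a maximal $\ell$-separated subset of $\{y\in\mathbb R^d:r\le|y|\le2\}$. Comparing volumes gives $|\mathcal Y|\le(5/\ell)^d\le d^{2d}$. For $y\in\mathcal Y$ let $A_y=B(0)\cap B(y,1+\ell)$. This set lies in a ball of squared radius $(1+\ell)^2-r^2/4\le1-r^2/5$, so that
$$\alpha(A_y)\le\eta^2. \tag{11}$$

Write $a_t(A)=\int_Aa_t\,d\alpha$, and define
$$Y_t(x)=a_t(B(x)),\qquad C_t(x)=\max_{y\in\mathcal Y}a_t(x+A_y),$$
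$$g_t(x)=\min\{Y_t(x),M\}\,\min\big\{1,(2-C_t(x)/\eta)_+\big\}.$$
By the maximality of $\mathcal Y$,
$$a_t\big(B(x)\cap B(x')\big)\le C_t(x)\qquad\text{whenever }|x-x'|\ge r. \tag{12}$$

Start from $a_0\equiv\mu$. Between births let $\partial_ta_t=g_ta_t$. When a point is born at $y$, set $a_t$ to zero on $B(y)$. The map $a_t\mapsto g_t$ is Lipschitz in the supremum norm and bounded by $M$, so the process is well defined. It satisfies the hypothesis of Theorem 4, and $a_t(x)\in\{0\}\cup[\mu,\mu e^M]$. Since the birth times have continuous distributions, we need not distinguish $a_t$ from $a_{t-}$ in expectations.

**Lemma 13.** *For all $x\in\mathcal X$, measurable $A$ and $0\le n\le d^3$,*
$$\mathbb E\big[a_t(x)\,a_t(A)^n\big]\le\mu^{n+1}e^{(n+1)^2\eta}\big(\alpha(A)+\eta^2\big)^n .$$

*Proof.* Let $x_1,\dots,x_k$ be at mutual distance at least $r$. The product $\prod_ia_t(x_i)$ jumps to zero when a point is born in $\bigcup_iB(x_i)$. Therefore
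$$\frac d{dt}\,\mathbb E\prod_ia_t(x_i)=\mathbb E\Big[\prod_ia_t(x_i)\Big(\sum_ig_t(x_i)-a_t\Big(\bigcup_iB(x_i)\Big)\Big)\Big]. \tag{13}$$
Let $I=\{i:g_t(x_i)>0\}$. For $i\in I$ we have $C_t(x_i)<2\eta$. By inclusion–exclusion and (12),
$$a_t\Big(\bigcup_{i\in I}B(x_i)\Big)\ge\sum_{i\in I}Y_t(x_i)-\binom k2 2\eta\ge\sum_ig_t(x_i)-k^2\eta .$$
Inserting this in (13) yields
$$\mathbb E\prod_ia_t(x_i)\le\mu^ke^{k^2\eta}. \tag{14}$$

Now write $a_t(A)^n$ as an integral over $(x_1,\dots,x_n)\in A^n$. Going through the points in order, call $x_i$ *new* if it is at distance at least $r$ from $x$ and from all earlier new points. Call it *old* otherwise. Bound $a_t$ by $\mu e^M$ at the old points, and apply (14) to $x$ and the new points. The expected integrand is then at most $\mu^{n+1}e^{(n+1)^2\eta}e^{Mj}$, where $j$ is the number of old points.

Given the earlier points, $x_i$ is old on a set of measure at most $nr^d$. Integrating out $x_n,\dots,x_1$ in turn, each integration contributes a factor of at most $\alpha(A)+nr^de^M$. The claim follows from (10). ∎

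*Proof of Proposition 12.* We omit the arguments $t$ and $x$. By (13) with $k=1$,
$$\frac d{dt}\,\mathbb Ea=-\mathbb E[a(Y-g)],\qquad\text{where}\quad0\le Y-g\le Y\,\mathbb 1\{Y>M\}+M\,\mathbb 1\{C>\eta\}.$$
Take $n=d^2$. Lemma 13 with $A=B(x)$ gives, for large $d$,
$$\mathbb E\big[aY\,\mathbb 1\{Y>M\}\big]\le M^{-n}\,\mathbb E[aY^{n+1}]\le2\mu^2(1+\theta/2)^{-d^2}.$$
Lemma 13 with $A=x+A_y$, together with (11), gives
$$M\,\mathbb E\big[a\,\mathbb 1\{C>\eta\}\big]\le M\eta^{-n}\sum_{y\in\mathcal Y}\mathbb E\big[a\,a_t(x+A_y)^n\big]\le2M\mu\,d^{2d}(2\mu\eta)^{d^2}.$$
Both bounds are less than $\eta/2$ for large $d$. This proves the first claim.

For the second claim, note that $g\le Y$ and $a\log(a/\mu)\ge0$. By Lemma 13 with $n=1$,
$$\frac d{dt}\,\mathbb E\Big[a\log\frac a\mu\Big]=\mathbb E\Big[ag+(g-Y)\,a\log\frac a\mu\Big]\le\mathbb E[aY]\le\mu^2(1+6\eta).\qquad∎$$

## 6. The generator approach

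We return to the general setting of Section 3. For admissible $\xi$ and $0\le t\le1$ define
$$q_t(x|\xi)=\beta\,\frac{Z_{1-t}(\xi+\delta_x)}{Z_{1-t}(\xi)},\qquad\mathcal A_th(\xi)=\int\big[h(\xi+\delta_y)-h(\xi)\big]\,q_t(y|\xi)\,\alpha(dy).$$
The integrand is taken to be zero where $q_t(y|\xi)=0$. The next lemma shows that $q_t(x|\cdot)$ solves the time-dependent backward equation for $\mathcal A_t$, with the conditional intensity at $x$ as its terminal value.

**Lemma 14.** *For admissible $\xi$ the following hold.*

(a) $\beta e^{-\beta\alpha(\mathcal X)}\,w(x|\xi)\le q_t(x|\xi)\le\beta\,w(x|\xi)$.

(b) $q_0(x|\varnothing)=\rho(x)$ *and* $q_1(x|\xi)=\beta w(x|\xi)$.

(c) $\partial_t\log Z_{1-t}(\xi)=-\int q_t(y|\xi)\,\alpha(dy)$.

(d) $\partial_tq_t(x|\xi)+\mathcal A_tq_t(x|\cdot)(\xi)=0$.

*Proof.* Since $\varphi\le1$, we have $u(\xi)\le Z_v(\xi)\le u(\xi)e^{\beta\alpha(\mathcal X)}$ and $Z_v(\xi+\delta_x)\le w(x|\xi)Z_v(\xi)$. This gives (a). Part (b) follows from (4) and $Z_0=u$.

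Termwise differentiation gives $\partial_vZ_v(\xi)=\beta\int Z_v(\xi+\delta_y)\,\alpha(dy)$, which is (c). It also gives
$$\partial_tq_t(x|\xi)=-\beta^2\int\frac{Z_{1-t}(\xi+\delta_x+\delta_y)}{Z_{1-t}(\xi)}\,\alpha(dy)+q_t(x|\xi)\int q_t(y|\xi)\,\alpha(dy).$$
The first term equals $-\int q_t(y|\xi)\,q_t(x|\xi+\delta_y)\,\alpha(dy)$, which proves (d). ∎

*Proof of Theorem 2.* Let $(\Xi_t)$ be the birth process with rate $q_t(x|\Xi_{t-})$. It stays admissible by Lemma 14(a). Write $f_t(x)=q_t(x|\Xi_t)$. By Lemma 14 and (5),
$$\mathbb Ef_t(x)=\rho(x),\qquad0\le f_t\le\beta. \tag{15}$$

Fix $x$ and consider the test function
$$h(t,\xi)=q_t(x|\xi)\log\frac{q_t(x|\xi)}{w(x|\xi)},$$
which we set to zero if $w(x|\xi)=0$. By Lemma 14, both $h$ and $\partial_th$ are bounded. Moreover $h(0,\varnothing)=\rho(x)\log\rho(x)$ and $\mathbb Eh(1,\Xi_1)=\rho(x)\log\beta$.

Abbreviate $q=q_t(x|\xi)$, $q^y=q_t(x|\xi+\delta_y)$ and $w=w(x|\xi)$, and suppose that $w>0$. Lemma 14(d) gives
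$$\partial_th=-\Big(\log\frac qw+1\Big)\int(q^y-q)\,q_t(y|\xi)\,\alpha(dy).$$
Since $w(x|\xi+\delta_y)=w\,\varphi(x,y)$, we obtain
$$\partial_th+\mathcal A_th=\int\Big[q^y\log\frac{q^y}{\varphi(x,y)\,q}-q^y+q\Big]\,q_t(y|\xi)\,\alpha(dy).$$
If $\varphi(x,y)=0$, then $q^y=0$ and the bracket equals $q$. Otherwise the inequality $a\log(a/b)-a\ge-b$ bounds the bracket below by $q-\varphi(x,y)q$. In both cases it is at least $J(x,y)q$. Therefore
$$\partial_th+\mathcal A_th\ge\int J(x,y)\,q_t(x|\xi)\,q_t(y|\xi)\,\alpha(dy).$$
This also holds for $w=0$, where both sides vanish. Applying (5) and integrating over $x$ gives
$$\int\rho\log\frac\beta\rho\,d\alpha\ge\int_0^1\mathbb E\iint J(x,y)f_t(x)f_t(y)\,\alpha(dx)\alpha(dy)\,dt .$$

By (7), the quadratic form $f\mapsto\iint Jff+\omega\int f^2$ is nonnegative, and hence convex. Jensen's inequality and (15) yield
$$\mathbb E\iint Jf_tf_t\ge\iint J\rho\rho+\omega\int\rho^2\,d\alpha-\omega\,\mathbb E\int f_t^2\,d\alpha\ge\iint J\rho\rho-\omega\int\rho(\beta-\rho)\,d\alpha .\qquad∎$$

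*Proof of Theorem 4.* Take $h(t,\xi)=\log Z_{1-t}(\xi)$. On admissible configurations $h$ is bounded, $h(1,\cdot)=0$ and $h(0,\varnothing)=\log Z$. The process $(H_t)$ stays admissible, and $q=q_t(x|H_{t-})$ is positive wherever $a=a_t(x)$ is positive. By (5) and Lemma 14(c),
$$\log Z=\mathbb E\int_0^1\!\!\int\Big(q+a\log\frac\beta q\Big)\,d\alpha\,dt .$$
The integrand equals
$$a\Big(\log\frac\beta a+1\Big)+\Big(a\log\frac aq-a+q\Big).$$
The second term measures the discrepancy between the two birth rates, and it is nonnegative. ∎

*Proof of Theorem 5.* Condition on the restriction of $\Xi$ to $A^c$, and let $T$ be the set of points of $A$ that are compatible with it. Then $\Xi|_A$ is the hard core process on $T$ with activity $\beta$.

Let $n(b)$ be the mean number of points of the hard core process on $T$ with activity $b$. It is nondecreasing, since $b\,n'(b)$ is a variance. Apply (3) with $h=1$, and use $1-w(x|\xi)\le\sum_{y\in\xi}J(x,y)$ together with the fact that the intensity is at most $b$. This gives
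$$n(b)\ge b\,\alpha(T)-b^2\iint_{T\times T}J\,d\alpha\,d\alpha .$$

Choose $b=\min\{\beta,K/\alpha(T)\}$ and put $Y=b\,\alpha(T)$. Then $n(\beta)\ge Y-\kappa$, and taking expectations gives
$$\mathbb EY\le\int_A\rho\,d\alpha+\kappa .$$

The conditional probability of $\{\Xi(A)=0\}$ is the reciprocal of the partition function on $T$, so it is at least $e^{-\beta\alpha(T)}$. This is at least $e^{-Y}-e^{-K}$, because either $Y=\beta\alpha(T)$ or $Y=K$. Jensen's inequality completes the proof. ∎
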